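\documentclass{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\tQ}{\widetilde{Q}}
\newcommand{\real}{\operatorname{Re}}
\newcommand{\imag}{\operatorname{Im}}
\newcommand{\br}[1]{\langle #1\rangle}

\title{Sharp Global Wellposedness of Cubic NLS in Modulation Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine all modulation spaces $M^s_{p,q}(\R)$, $1\le p\le\infty$, $1\le q<\infty$, in which the cubic nonlinear Schr\"odinger equation is globally wellposed with Lipschitz dependence on the data. For either sign of the nonlinearity, this happens if and only if $s\ge0$ and either $q\le2$ or $s+\frac1p+\frac1q>\frac12$. The range contains $M_{\infty,1}$, where the focusing problem was open, and the endpoint $M_{\infty,2}\supset L^2(\R)+L^2(\T)$. For all other exponents with $s\ge0$ the flow is discontinuous, even as a map into distributions.
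\end{abstract}

\maketitle

\section{Introduction}

Conservation of mass makes the cubic nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{eq:NLS}
\begin{cases}
iu_t+u_{xx}=2\mu|u|^2u,\\
u(0)=u_0,
\end{cases}
\end{equation}
globally solvable in $L^2(\R)$ and in $L^2(\T)$, both in the defocusing case $\mu=1$ and in the focusing case $\mu=-1$. Much less is known for nonperiodic data of infinite mass. Such data are conveniently measured in Feichtinger's modulation spaces $M^s_{p,q}$ \cite{feichtinger}, all of which are preserved by the linear flow. The exponent $p$ describes the decay, with no decay at $p=\infty$, and $s$ and $q$ describe the regularity.

We call \eqref{eq:NLS} \emph{globally wellposed} in $M^s_{p,q}$ if solutions with smooth data exist for all times and if, for every $T$, the solution map extends to a map $M^s_{p,q}\to C([-T,T],M^s_{p,q})$ which is Lipschitz on bounded sets. We always take $q<\infty$, so that smooth data are dense and the linear flow is continuous in time. Theorems \ref{thm:main}, \ref{thm:ill} and \ref{thm:illneg} together give the following classification.

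\medskip
\emph{Let $\mu=\pm1$, $s\in\R$, $1\le p\le\infty$ and $1\le q<\infty$. Then \eqref{eq:NLS} is globally wellposed in $M^s_{p,q}(\R)$ if and only if}
\begin{equation}\label{eq:range}
s\ge0\qquad\text{and}\qquad\Big(q\le2\quad\text{or}\quad s+\frac1p+\frac1q>\frac12\Big).
\end{equation}
\medskip

Local solutions in modulation spaces that are algebras come from Picard iteration, see for example \cite{benyi}. For $s=0$ and $q>1$, local results are due to Guo \cite{guo} for $p=2\le q$, to Chaichenets--Hundertmark--Kunstmann--Pattakos \cite{chkp2} for a range with $q\le2$, to Schippa \cite{schippa} for $M_{4,2}$, and to Klaus \cite{klaus} for $1/q>|1-2/p|$. Oh--Wang \cite{ohwang} proved that Guo's solutions are global, and \cite{chkp1} gives global existence for data in $M_{p,p'}$ with $p$ near $2$. Our starting point is the paper \cite{klaus}. It proves global wellposedness in $M_{p,q}$ for $q\le p\le2$ and, for $\mu=1$ and $p<\infty$, in $M^1_{p,1}$ and in $M^s_{p,q}$ with $s>2-1/q$. It leaves $p=\infty$ as an open problem. Two recent preprints reach that exponent. Kotani--Wang--Xu--Zhang \cite{kwxz} obtain global wellposedness in $M^5_{\infty,1}$, and global solutions for data in $W^{5,\infty}$, for both signs. Klaus \cite{klaus26} obtains global wellposedness in $M_{\infty,1}$ for $\mu=1$, and explains why his argument does not apply to $\mu=-1$.

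The range \eqref{eq:range} contains this missing focusing case, and at $p=\infty$ it extends to $M_{\infty,2}$. The latter space contains $L^2(\R)$, the periodic $L^2_{\rm loc}$ functions of every period, and the bounded H\"older functions of exponent larger than $1/2$. So any finite sum of such functions has a global solution. Moreover $L^2(\R)+L^2(\T)$ is invariant (Corollary \ref{cor:tooth}); the global result of \cite{klauskunstmann} for this kind of sum concerns $H^1(\R)+H^{3/2+}(\T)$ and $\mu=1$. To our knowledge even local wellposedness is new when $s=0$ and $1/q<|1-2/p|$.

The proof has a local and a global part. The local part is a trilinear estimate in an $L^p$ variant of Bourgain's spaces \cite{bourgain}, and does not use integrability. The global part borrows its framework from \cite{klaus26}: a positive conserved density is built from a Riccati equation and integrated over long moving windows, whose length is tied to the scaling of the equation. Microscopic conservation laws for NLS were used earlier in \cite{hgkv}, Galilean boosts of conserved quantities in \cite{ohwang}, and differences of two spectral parameters in \cite{kvz,klaus}. Unlike \cite{klaus26}, we use the density only at small amplitude, where the sign of $\mu$ plays no role. This gives an estimate which is linear in the windowed norm, however large that norm is. For $p<\infty$ the windowed norm becomes small under scaling. For $p=\infty$ it does not, and we use an induction in which the solution is rescaled at every step and compared again with its initial value.

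Section \ref{sec:mod} collects the facts on modulation spaces and windows. Section \ref{sec:spaces} sets up the iteration spaces, and Section \ref{sec:lwp} proves the trilinear estimates. Global wellposedness is proved in Section \ref{sec:gwp}, and the necessity of \eqref{eq:range} in Section \ref{sec:ill}.

\section{Modulation Spaces}\label{sec:mod}

We write $D=-i\partial_x$, $S(t)=e^{it\partial_x^2}$ and $\br{x}=(1+x^2)^{1/2}$. The spectrum of a function is the support of its Fourier transform. Implicit constants may depend on the exponents. Fix a real even $\sigma\in C_c^\infty((-1,1))$ with $\sum_{n\in\Z}\sigma(\cdot-n)=1$, and put
\[
\square_n=\sigma(D-n),\qquad \|f\|_{M^s_{p,q}}=\big\|\br n^s\|\square_nf\|_{L^p}\big\|_{\ell^q_n},\qquad M_{p,q}=M^0_{p,q}.
\]
The following facts are standard, see \cite[Sections 2 and 4]{klaus}. The spaces increase with $p$ and $q$, and $M^s_{p,q}\subset M_{p,r}$ if $1/q<1/r<s+1/q$. The group $S(t)$ is bounded on them, locally uniformly in $t$. Finally,
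\begin{equation}\label{eq:module}
\|fg\|_{M_{p,q}}\lesssim\|f\|_{M_{p,q}}\|g\|_{M_{\infty,1}}.
\end{equation}

Our smooth data are the elements of $\D_p=\bigcap_sM^s_{p,1}$, that is, the functions with all derivatives in $L^p$. They are dense in $M^s_{p,q}$, also for $p=\infty$, because $\sigma(D/n)f\to f$. Picard iteration and Gronwall's inequality give the next lemma, see \cite[Sections 4.1 and 5.2]{klaus}.

\begin{lemma}\label{lem:smooth}
For $u_0\in\D_p$ there is a unique maximal solution $u\in C(I,M_{\infty,1})$ of \eqref{eq:NLS}. It belongs to $C^1(I,M^s_{p,1})$ for every $s$, and $\|u(t)\|_{M_{\infty,1}}$ is unbounded near any finite endpoint of $I$.
\end{lemma}

We call these \emph{smooth solutions}. They are preserved by $u\mapsto\bar u(-t)$, so we only consider positive times. They are also preserved by
\[
G_nu(t,x)=e^{-inx-in^2t}u(t,x+2nt),\qquad u_\lambda(t,x)=\lambda^{-1}u(\lambda^{-2}t,\lambda^{-1}x).
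\]
We have $G_aG_n=G_{a+n}$ and $\square_aG_n=G_n\square_{a+n}$. For functions of $x$ we write $f_\lambda=\lambda^{-1}f(\cdot/\lambda)$.

\begin{definition}
For $2\le p\le\infty$ and $R\ge1$ the windowed norms are
\[
\|f\|_{p;R}=\big\|\,\|f\|_{L^2([Ry,Ry+R])}\big\|_{\ell^p_y(\Z)},\qquad
\|f\|_{p,q;R}=\big\|\,\|\square_nf\|_{p;R}\big\|_{\ell^q_n}.
\]
For a function $u$ on $I\times\R$ we set
\[
\|u\|_{p,q;R,I}=\Big\|\sup_{t\in I}\|\square_nu(t)\|_{p;R}\Big\|_{\ell^q_n},\qquad
[u]_{q,I}=\Big\|\sup_{t\in I}\|\square_nu(t)\|_{L^\infty}\Big\|_{\ell^q_n}.
\]
\end{definition}

No implicit constant below depends on $R$. A translation changes $\|\cdot\|_{p;R}$ by at most a factor $2$, so convolution with an $L^1$ kernel is bounded for this norm. In particular, for $\kappa\in\{1,2\}$,
\begin{equation}\label{eq:mult}
\|\square_n(\kappa+\partial)^{-1}f\|\lesssim\br n^{-1}\|\square_nf\|,\qquad\|\square_n\partial f\|\lesssim\br n\|\square_nf\|,
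\end{equation}
both in $\|\cdot\|_{p;R}$ and in $L^p$. We also have
\begin{equation}\label{eq:compare}
\|\square_nf\|_{L^\infty}+\|\square_nf\|_{L^p}\lesssim\|\square_nf\|_{p;R}\le R^{\frac12-\frac1p}\|\square_nf\|_{L^p}.
\end{equation}
The second inequality is H\"older's. The first holds for $R=1$ because $\square_nf$ is reproduced by convolution with a modulation of a fixed Schwartz function, and then for $R\ge1$ because $\ell^2\subset\ell^p$.

Let $\phi$ be the convolution of $\br x^{-2}$ with a nonzero nonnegative Schwartz function with spectrum in $[-1,1]$. Then $\phi$ has spectrum in $[-1,1]$, $\phi\sim\br x^{-2}$, $|\phi'|\le\phi$ and $|\phi''|\lesssim\phi$. For $\psi\in\{\phi,\phi',\phi''\}$ and $y\in\Z$ write $\psi_y(x)=\psi(x/R-y)$.

\begin{lemma}\label{lem:pairing}
For $f,g\in M_{\infty,1}$ and $\psi\in\{\phi,\phi',\phi''\}$,
\begin{align}
\Big\|\int\psi_yf\bar g\,dx\Big\|_{\ell^{p/2}_y}&\lesssim\sum_{|a-b|\le3}\|\square_af\|_{p;R}\|\square_bg\|_{p;R},\label{eq:pairing}\\
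\Big\|\int\phi_y|f|^2\,dx\Big\|_{\ell^{p/2}_y}&\sim\|f\|_{p;R}^2\lesssim\sum_a\|\square_af\|_{p;R}^2.\label{eq:orth}
\end{align}
\end{lemma}
\begin{proof}
The equivalence in \eqref{eq:orth} follows from $\phi\sim\br x^{-2}$ and Young's inequality in $\ell^{p/2}$. The integral of $\psi_y\,\square_af\,\overline{\square_bg}$ vanishes for $|a-b|>3$, because $0$ is not in the spectrum of the integrand. Cauchy--Schwarz and the equivalence bound the other terms, which proves \eqref{eq:pairing}. The case $f=g$, $\psi=\phi$ gives the last inequality.
\end{proof}

\begin{lemma}\label{lem:scaling}
For $2\le p\le\infty$, $\lambda,R\ge1$ and $f\in\D_p$,
\begin{align}
\|f_\lambda\|_{p,q;\lambda R}&\lesssim\lambda^{-1/\max(q,2)}\|f\|_{p,q;R},\label{eq:sc1}\\
\|f_\lambda\|_{M_{\infty,q}}&\lesssim\lambda^{-1/q}\|f\|_{M_{\infty,q}},\qquad [u_\lambda]_{q,\lambda^2I}\lesssim\lambda^{-1/q}[u]_{q,I},\label{eq:sc2}\\
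\|f\|_{M_{p,q}}&\lesssim\lambda^2\|f_\lambda\|_{M_{p,q}}.\label{eq:sc3}
\end{align}
\end{lemma}
\begin{proof}
We have $\square_kf_\lambda=(P_kf)_\lambda$ with $P_k=\sigma(D/\lambda-k)$, and $P_k\square_n=0$ unless $n\in A_k=\{n:|n-\lambda k|\le2\lambda\}$. Each $A_k$ has $O(\lambda)$ elements, and each $n$ lies in at most five of these sets. By \eqref{eq:orth},
\[
\|\square_kf_\lambda\|_{p;\lambda R}=\lambda^{-1/2}\|P_kf\|_{p;R}\lesssim\lambda^{-1/2}\Big(\sum_{n\in A_k}\|\square_nf\|_{p;R}^2\Big)^{1/2}.
\]
The triangle inequality gives
\[
\|\square_kf_\lambda\|_{L^\infty}\lesssim\lambda^{-1}\sum_{n\in A_k}\|\square_nf\|_{L^\infty},\qquad
\|\square_nf\|_{L^p}\lesssim\lambda\sum_{k:\,n\in A_k}\|\square_kf_\lambda\|_{L^p}.
\]
Now compare the norms on $A_k$ with the $\ell^q(A_k)$ norm, and sum.
\end{proof}

\section{The Iteration Spaces}\label{sec:spaces}

Fix $\rho\in(2,\infty]$, and let $1\le p\le\rho$ and $0<T\le1$. For continuous $w:\R\to L^p$ define
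\[
\|w\|_{Y_p}=\|w\|_{L^\infty_tL^p_x}+\sup_{h>0}h^{-1/2}\|w(\cdot+h)-w\|_{L^\rho_tL^p_x}.
\]
A function on $[0,T]$ is measured in $Y_p$ after extending it by $w(0)$ to the left and by $w(T)$ to the right.

\begin{definition}
The space $X^s_{p,q}$ consists of the $u\in C([0,T],M^s_{p,q})$ with
\[
\|u\|_{X^s_{p,q}}=\big\|\br n^s\|G_n\square_nu\|_{Y_p}\big\|_{\ell^q_n}<\infty.
\]
We omit $s$ when it is zero. On other time intervals the space is defined by translation.
\end{definition}

This is a Banach space, and $\sigma(D/n)u\to u$ in it by dominated convergence.

Suppose that $w$ is $A$-Lipschitz with values in $L^p$, vanishes to the left of an interval of length $\tau\le1$, and is constant to the right of it. Then $\|w(\cdot+h)-w\|_{L^\rho L^p}\le A\min(h,\tau)(h+\tau)^{1/\rho}$, and hence
\begin{equation}\label{eq:lip}
\|w\|_{Y_p}\lesssim A\tau^{1/2}.
\end{equation}
It follows that the $X^s_{p,q}$ norm of a smooth solution with data in $\D_p$ is finite, is continuous in $T$, and tends to $\|u_0\|_{M^s_{p,q}}$ as $T\to0$. Since $G_n$ maps free solutions to free solutions, \eqref{eq:lip} also gives
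\begin{equation}\label{eq:linear}
\|S(t)f\|_{X^s_{p,q}}\lesssim\|f\|_{M^s_{p,q}}.
\end{equation}

The letters $L,L',J,K,\Lambda$ denote numbers in $\{1,2,4,\dots\}$ in this section and the next. Fix $\vartheta\in C_c^\infty((-1,1))$ equal to $1$ on $[-\frac12,\frac12]$. Let $Q_L=\vartheta(-i\partial_t/L)$, $\Delta_1=Q_1$, and $\Delta_L=Q_L-Q_{L/2}$ for $L\ge2$. Writing $w-Q_Lw$ as an average of differences, we get
\begin{equation}\label{eq:highmod}
\|w-Q_Lw\|_{L^\rho L^p}\lesssim L^{-1/2}\|w\|_{Y_p}.
\end{equation}
Forcing terms are measured in
\[
\|F\|_{\Nc_\delta}=\sup_LL^{\delta-1/2}\|Q_LF\|_{L^\rho_tL^p_x}.
\]

\begin{lemma}\label{lem:duhamel}
Let $0\le\delta<1/2$ and $F\in C_c(\R,L^p)$. Then the function $w(t)=\int_0^tS(t-t')\square_0F(t')\,dt'$ on $[0,T]$ satisfies $\|w\|_{Y_p}\lesssim T^\delta\|F\|_{\Nc_\delta}$.
\end{lemma}
\begin{proof}
Let $\|F\|_{\Nc_\delta}=1$ and $0<h\le1$. The function $t\mapsto\int_t^{t+h}\Delta_LF$ is the convolution of $\Delta_LF$ with a kernel whose $L^a$ norm is $O(\min(h,L^{-1})^{1/a})$ for $1\le a\le2$. For $hL\le1$ take the indicator function of $[-h,0]$. For $hL>1$ take a difference of two translates of $k(Lt)$, where $k\in\Sc$ has Fourier transform $1/(i\tau)$ on $\frac14\le|\tau|\le1$. Summing over $L$ gives
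\[
\Big\|\int_t^{t+h}F\Big\|_{L^\rho_tL^p_x}\lesssim h^{\frac12+\delta},\qquad
\Big\|\int_t^{t+h}F\Big\|_{L^\infty_tL^p_x}\lesssim h^{\frac12+\delta-\frac1\rho}.
\]
These bounds show that $w_0=\int_0^t\square_0F$ on $[0,T]$ satisfies $\|w_0\|_{Y_p}\lesssim T^\delta$. Indeed, for $h\le T$ we use the first bound on $[0,T-h]$ and the second on $[-h,0]\cup[T-h,T]$. For $h>T$ the difference is supported in an interval of length $2h$ and is $O(T^{1/2+\delta-1/\rho})$. Finally, $w-w_0=i\int_0^tS(t-t')\partial_x^2w_0\,dt'$ is Lipschitz with constant $O(T^\delta)$, because $w_0$ has spatial spectrum in $[-1,1]$. So \eqref{eq:lip} applies to it.
\end{proof}

\begin{definition}
A wave of frequency $a\in\Z$ is a function $v\in C(\R,L^p)$ with spatial spectrum in $[a-1,a+1]$ and
\[
|v|_p=\|G_av\|_{Y_p}+\|v\|_{L^\rho_tL^p_x}<\infty.
\]
Its truncations are $\tQ_Lv=G_a^{-1}Q_LG_av$.
\end{definition}

Bernstein's inequality and \eqref{eq:highmod} give
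\begin{equation}\label{eq:wave}
\|v\|_{L^\infty_{t,x}}\lesssim|v|_\rho\lesssim|v|_p,\qquad|\tQ_Lv|_p\lesssim|v|_p,\qquad\|v-\tQ_Lv\|_{L^\rho L^p}\lesssim L^{-1/2}|v|_p.
\end{equation}
The space-time spectrum of $\tQ_Lv$ lies in
\begin{equation}\label{eq:spectrum}
\{(\tau,a+\eta):\ |\eta|\le1,\ |\tau+a^2+2a\eta|\le L\}.
\end{equation}

\begin{lemma}\label{lem:envelope}
Let $v$ be a wave of frequency $a$ and let $|a-b|\le2^{11}$. Then $\|G_bv\|_{Y_p}\lesssim|v|_p$. Moreover $|v(t,x)|\le H(x-2bt)$ for a function $H$ with $\|H\|_{L^\rho}+\|H\|_{L^\infty}\lesssim|v|_\rho$.
\end{lemma}
\begin{proof}
Put $w=G_av$ and $\tilde w=G_bv=G_{b-a}w$. By Bernstein's inequality,
\[
\|\tilde w(t+h)-\tilde w(t)\|_{L^p}\lesssim\|w(t+h)-w(t)\|_{L^p}+\min(h,1)\|w(t)\|_{L^p},
\]
which proves the first claim. Let $H(x)=\sup_t|\tilde w(t,x)|$. Bernstein's inequality in $t$, for fixed $x$, and \eqref{eq:highmod} give
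\[
\|H\|_{L^\rho}\lesssim\sum_LL^{1/\rho}\|\Delta_L\tilde w\|_{L^\rho_{t,x}}\lesssim\sum_LL^{1/\rho-1/2}|v|_\rho\lesssim|v|_\rho.
\]
The $L^\infty$ bound is part of \eqref{eq:wave}.
\end{proof}

\section{Local Wellposedness via Trilinear Estimates}\label{sec:lwp}

Equation \eqref{eq:NLS} reads $u=S(t)u_0+N(u,u,u)$, where
\[
N(u^1,u^2,u^3)=-2i\mu\int_0^tS(t-t')\big(u^1\overline{u^2}u^3\big)(t')\,dt'.
\]
In view of \eqref{eq:linear}, the local theory reduces to estimates for $N$.

\subsection{Two bilinear estimates}

The first estimate treats pairs of waves with a fixed difference or a fixed sum of frequencies.

\begin{lemma}\label{lem:bilinear}
Let $(v_i,\tilde v_i)$ be finitely many pairs of waves with frequencies $(a_i,b_i)$, where the $a_i$ are distinct and $\Lambda\le\br{a_i-b_i}<2\Lambda$. Put $d_i=|v_i|_\rho|\tilde v_i|_\rho$.
\begin{enumerate}
\item If $a_i-b_i=m$ for all $i$, with $|m|\ge4$, then $\|\sum_iv_i\overline{\tilde v_i}\|_{L^\rho_tL^\infty_x}\lesssim\Lambda^{-1/\rho}\|d\|_{\ell^{\rho'}}$.
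\item If $a_i+b_i=m$ for all $i$, then $\|\sum_iv_i\tilde v_i\|_{L^\rho_tL^\infty_x}\lesssim\Lambda^{-1/\rho}\|d\|_{\ell^{\rho'}}$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $\rho=\infty$ this is the triangle inequality, so let $\rho<\infty$. The sums have spatial spectrum in $[m-2,m+2]$, so it suffices to bound them in $L^\rho_{t,x}$.

For $L\ge\Lambda$ let $F_{i,L}$ be the $i$th product with both factors truncated by $\tQ_L$. By \eqref{eq:spectrum} its spectrum lies in the parallelogram given by $|\xi-m|\le2$ and
\begin{align*}
|\tau+2a_i\xi-m^2|&\le CL&&\text{in case (1)},\\
\big|\tau+m(\xi-m)+\tfrac12m^2+\tfrac12(a_i-b_i)^2\big|&\le CL&&\text{in case (2)}.
\end{align*}
Dilate each parallelogram by $3/2$ about its center. A point then lies in $O(L/\Lambda)$ of them, because $|\xi|\sim\Lambda$ in case (1) and $\br{a_i-b_i}\sim\Lambda$ in case (2). Let $\Pi_i$ be Fourier multipliers whose symbols are affine images of one bump function, equal to $1$ on the parallelograms and supported in the dilates. The map $(F_i)\mapsto\sum\Pi_iF_i$ has norm $O(1)$ from $\ell^1L^\infty$ to $L^\infty$, and norm $O((L/\Lambda)^{1/2})$ from $\ell^2L^2$ to $L^2$. Interpolating as in \cite{tvv}, we find
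\begin{equation}\label{eq:tvv}
\Big\|\sum_iF_i\Big\|_{L^\rho_{t,x}}\lesssim(L/\Lambda)^{1/\rho}\big\|\,\|F_i\|_{L^\rho_{t,x}}\big\|_{\ell^{\rho'}_i}
\end{equation}
whenever $F_i$ has spectrum in the $i$th parallelogram.

We have $\|F_{i,\Lambda}\|_{L^\rho}\lesssim\Lambda^{-1/\rho}d_i$. For $a_i\ne b_i$ this follows from Lemma \ref{lem:envelope} and the change of variables $(t,x)\mapsto(x-2a_it,x-2b_it)$. For $a_i=b_i$ it is H\"older's inequality. For $L>\Lambda$, \eqref{eq:wave} gives $\|F_{i,L}-F_{i,L/2}\|_{L^\rho}\lesssim L^{-1/2}d_i$. We apply \eqref{eq:tvv} to each term of the telescoping series and use
\[
\sum_{L>\Lambda}(L/\Lambda)^{1/\rho}L^{-1/2}\lesssim\Lambda^{-1/2}\le\Lambda^{-1/\rho}.\qedhere
\]
\end{proof}

The second estimate concerns the potential generated by pairs of nearly equal frequency.

\begin{lemma}\label{lem:potential}
Let $1\le r<\infty$, $1/\rho+1/r>1/2$ and $|b|\le2^{11}$. For $j$ in a finite subset of $\Z$, let $v_j,\tilde v_j$ be waves of frequencies $j$ and $j+b$ which vanish for $t\notin[-1,2]$. Then $V=\sum_jv_j\overline{\tilde v_j}$ satisfies
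\[
\|Q_LV\|_{L^\rho_tL^\infty_x}\lesssim L^{1/\rho}\,\big\||v_j|_\rho\big\|_{\ell^r}\big\||\tilde v_j|_\rho\big\|_{\ell^r}.
\]
\end{lemma}
\begin{proof}
Put $d_j=|v_j|_\rho|\tilde v_j|_\rho$. If $\rho=\infty$, then $r<2$ and $\|V\|_{L^\infty}\lesssim\sum d_j$ suffices. Let $\rho<\infty$. The term $j=0$ contributes $O(d_0)$. Let $V_J$ be the part of $V$ with $J\le|j|<2J$; all sums and sequence norms below are over this range. By Lemma \ref{lem:envelope},
\[
|V_J(t,x)|\le W(t,x):=\sum_jd_jH_j(x-2jt),\qquad\|H_j\|_{L^{\rho/2}}+\|H_j\|_{L^\infty}\lesssim1.
\]
The kernel of $Q_L$ is $O(L\br{Lh}^{-4})$, and $\br t\lesssim\br{Lh}$ if $t-h\in[-1,2]$. Substituting $y=2jh$ in the $j$th term gives
\begin{align*}
|Q_LV_J(t,x)|&\lesssim\br t^{-2}\int L\br{Lh}^{-2}W(t-h,x)\,dh\\
&\lesssim\br t^{-2}\int\frac LJ\Big\langle\frac{Ly}J\Big\rangle^{-2}W(t,x+y)\,dy\lesssim\br t^{-2}(L/J)^{1/\rho}\|W(t)\|_{L^\rho}.
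\end{align*}

We estimate $W$ by C\'ordoba's argument \cite{cordoba}. H\"older's inequality gives
\[
W^\rho\le\Big(\sum_jd_j^{\rho'}\Big)^{\rho-2}\Big(\sum_jd_j^{\rho'/2}H_j(x-2jt)^{\rho/2}\Big)^2.
\]
For every unit interval $I$,
\[
\int_I\int_\R H_j(x-2jt)^{\rho/2}H_{j'}(x-2j't)^{\rho/2}\,dx\,dt\lesssim\br{j-j'}^{-1}.
\]
So Schur's test yields $\|W\|_{L^\rho(I\times\R)}\lesssim\log(2J)\|d\|_{\ell^{\rho'}}$. Also $\|d\|_{\ell^{\rho'}}\lesssim J^{\max(0,1/\rho'-2/r)}\|d\|_{\ell^{r/2}}$. Altogether
\[
\|Q_LV_J\|_{L^\rho L^\infty}\lesssim L^{1/\rho}\log(2J)\big(J^{-1/\rho}+J^{1-2/\rho-2/r}\big)\|d\|_{\ell^{r/2}}.
\]
Both powers of $J$ are negative, so we can sum over $J$.
\end{proof}

\subsection{The range $1/p+1/q>1/2$}

\begin{proposition}\label{prop:trilinear}
Let $1\le p\le\rho$, $2<\rho\le\infty$, $1\le r\le q<\infty$, $s\ge0$ and $1/\rho+1/r>1/2$. There is $\delta>0$ such that for $0<T\le1$,
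\begin{align}
\|N(u^1,u^2,u^3)\|_{X_{p,r}}&\lesssim T^\delta\sum_{i=1}^3\|u^i\|_{X_{p,r}}\prod_{i'\ne i}\|u^{i'}\|_{X_{\rho,r}},\label{eq:tri1}\\
\|N(u^1,u^2,u^3)\|_{X^s_{p,q}}&\lesssim T^\delta\sum_{i=1}^3\|u^i\|_{X^s_{p,q}}\prod_{i'\ne i}\|u^{i'}\|_{X_{p,r}}.\label{eq:tri2}
\end{align}
\end{proposition}

Here and in Proposition \ref{prop:endpoint} we prove the estimates for functions with compact spatial spectrum, and $N$ is extended by continuity. On smooth solutions the extension is the Duhamel integral.

\begin{proof}
Set
\[
\tilde r=\max(r,\rho'),\qquad\nu=\frac1\rho+\frac1{\tilde r}-\frac12\in\Big(0,\frac12\Big],\qquad\delta=\min\Big(\frac\nu2,\frac12-\frac1\rho\Big).
\]
Let $c^i_a=\|G_a\square_au^i\|_{Y_p}$ and $\tilde c^i_a=\|G_a\square_au^i\|_{Y_\rho}\lesssim c^i_a$, and define
\begin{gather*}
\omega(n_1,n_2,n_3)=\sum_{i=1}^3c^i_{n_i}\prod_{i'\ne i}\tilde c^{i'}_{n_{i'}},\\
\Omega_n=\Big(\sum_{|n_1-n_2+n_3-n|\le3}\omega(n_1,n_2,n_3)^r\Big)^{1/r}.
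\end{gather*}
We will show
\begin{equation}\label{eq:block}
T^{-\delta}\|G_n\square_nN\|_{Y_p}\lesssim\Omega_n+\|\tilde c^2\|_{\ell^r}\sum_{|k|<2^{10}}\big(\|\tilde c^1\|_{\ell^r}c^3_{n+k}+\|\tilde c^3\|_{\ell^r}c^1_{n+k}\big).
\end{equation}
The $\ell^r$ norm of \eqref{eq:block} gives \eqref{eq:tri1}. For \eqref{eq:tri2} we use $\tilde c\lesssim c$, the bound $\br n^s\lesssim\sum_i\br{n_i}^s$, and Young's inequality $\ell^{q/r}*\ell^1*\ell^1\subset\ell^{q/r}$ for the $r$th powers.

Replacing $u^i$ by $G_nu^i$ shifts all the sequences, so it suffices to prove \eqref{eq:block} for $n=0$. Multiply the extension of $G_a\square_au^i$ by a fixed cutoff in $C_c^\infty((-1,2))$ which equals $1$ on $[0,1]$, and apply $G_a^{-1}$. This gives a wave $v^i_a$ of frequency $a$ which equals $\square_au^i$ on $[0,T]$, with $|v^i_a|_p\lesssim c^i_a$ and $|v^i_a|_\rho\lesssim\tilde c^i_a$. By Lemma \ref{lem:duhamel} it suffices to bound
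\begin{equation}\label{eq:F}
\sum_{j,k}v^1_j\,\overline{v^2_{j+k+l}}\,v^3_k
\end{equation}
in $\Nc_\delta$ for each fixed $|l|\le3$. We will use Young's inequality in the form
\begin{equation}\label{eq:young}
\|Q_LF\|_{L^\rho L^p}\lesssim L^{1/\rho}\|F\|_{L^{\rho/2}L^p},\qquad\text{which gives}\qquad\|F\|_{\Nc_\delta}\lesssim\|F\|_{L^{\rho/2}L^p}.
\end{equation}

\emph{Resonant terms.} Fix $|k|<2^{10}$ and sum over any set of $j$. The result is $Vv$, with $v=v^3_k$ and $V$ as in Lemma \ref{lem:potential}. Comparing time frequencies,
\[
Q_L(Vv)=Q_L(Q_{4L}V\cdot Q_Lv)+\sum_{L'>L}Q_L(Q_{4L'}V\cdot\Delta_{L'}v).
\]
Lemma \ref{lem:envelope} gives $\|v\|_{Y_p}\lesssim c^3_k$. In the first term we put $Q_Lv$ in $L^\infty L^p$, and in the others we use \eqref{eq:young} and \eqref{eq:highmod}. With Lemma \ref{lem:potential} this gives
\[
\|Q_L(Vv)\|_{L^\rho L^p}\lesssim L^{1/\rho}\Big(1+\sum_{L'>L}(L')^{1/\rho-1/2}\Big)\|\tilde c^1\|_{\ell^r}\|\tilde c^2\|_{\ell^r}c^3_k.
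\]
This is acceptable since $1/\rho\le1/2-\delta$. The remaining terms with $|j|<2^{10}$ are symmetric.

\emph{Nonresonant terms.} Let $F_{JK}$ be the part of \eqref{eq:F} with $J\le|j|<2J$ and $K\le|k|<2K$, where $J,K\ge2^{10}$. By symmetry assume $K\le J$. Put $L_0=JK/16$, write $\underline v=\tQ_{L_0}v$, and split each product as
\begin{equation}\label{eq:split}
v^1\overline{v^2}v^3=\underline v^1\overline{\underline v^2}\underline v^3+(v^1-\underline v^1)\overline{\underline v^2}\underline v^3+v^1\overline{(v^2-\underline v^2)}\underline v^3+v^1\overline{v^2}(v^3-\underline v^3).
\end{equation}
By \eqref{eq:spectrum}, the time frequencies of the first term satisfy
\[
|\tau-2jk|\le10(|j|+|k|)+15+3L_0\le|jk|.
\]
So $Q_L$ annihilates this term unless $L\ge JK$. We estimate it in $L^\rho L^p$, with $\underline v^1$ in $L^\infty L^p$. We estimate the other three terms by \eqref{eq:young}, with the factor $v^i-\underline v^i$ in $L^\rho L^p$, where it gains $L_0^{-1/2}$. The outcome is
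\begin{equation}\label{eq:FJK}
\|F_{JK}\|_{\Nc_\delta}\lesssim(JK)^{\delta-1/2}(B_1+B_2+B_3),
\end{equation}
where
\begin{gather*}
B_1=\sum_jc^1_j\Big\|\sum_k\overline{\underline v^2_{j+k+l}}\,\underline v^3_k\Big\|_{L^\rho L^\infty},\qquad
B_3=\sum_kc^3_k\Big\|\sum_jv^1_j\,\overline{v^2_{j+k+l}}\Big\|_{L^\rho L^\infty},\\
B_2=\sum_mc^2_{m+l}\Big\|\sum_{j+k=m}v^1_j\,\underline v^3_k\Big\|_{L^\rho L^\infty}.
\end{gather*}
Write $\omega_{jk}=\omega(j,j+k+l,k)$, so that $\|\omega_{jk}\|_{\ell^{\tilde r}_{j,k}}\le\Omega_0$. By Lemma \ref{lem:bilinear}(1) and H\"older's inequality,
\[
B_1\lesssim J^{-1/\rho}\sum_j\|\omega_{jk}\|_{\ell^{\rho'}_k}\lesssim J^{-1/\rho}J^{1-1/\tilde r}K^{1/\rho'-1/\tilde r}\,\Omega_0=(JK)^{1/2-\nu}\Omega_0.
\]
The same bound holds for $B_3$.

In $B_2$ we split according to $\Lambda\le\br{j-k}<2\Lambda$. There are $O(J)$ values of $m$, and $O(\min(K,\Lambda))$ pairs $(j,k)$ for each $m$ and $\Lambda$. Lemma \ref{lem:bilinear}(2) gives
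\[
B_2\lesssim\sum_\Lambda\Lambda^{-1/\rho}J^{1-1/\tilde r}\min(K,\Lambda)^{1/2-\nu}\,\Omega_0.
\]
If $K\le J/4$, only $\Lambda\sim J$ occurs and $B_2\lesssim(JK)^{1/2-\nu}\Omega_0$. Otherwise $K\sim J$ and $\Lambda\lesssim J$, so that
\[
B_2\lesssim\big(J^{1-1/\tilde r}+J^{1-2\nu}\big)\log J\;\Omega_0.
\]
Since $2\delta\le\nu<1/\tilde r$, the right side of \eqref{eq:FJK} is summable in $J$ and $K$, with sum $O(\Omega_0)$.
\end{proof}

\subsection{The endpoint $M_{\infty,2}$}

Here there is no power of $T$, and the dyadic summation is replaced by an inequality of Hilbert type.

\begin{proposition}\label{prop:endpoint}
Let $\rho=\infty$, $1\le p\le\infty$ and $0<T\le1$. For each $i\in\{1,2,3\}$,
\[
\|N(u^1,u^2,u^3)\|_{X_{p,2}}\lesssim\|u^i\|_{X_{p,2}}\prod_{i'\ne i}\|u^{i'}\|_{X_{\infty,2}}.
\]
\end{proposition}
\begin{proof}
Keep the waves from the previous proof. Let $f^i=c^i$, and $f^{i'}=\tilde c^{i'}$ for $i'\ne i$. By H\"older's inequality, a single term of \eqref{eq:F} has $\Nc_0$ norm $O(f^1_jf^2_{j+k+l}f^3_k)$. If $|j|,|k|\ge2^{10}$, we gain a factor $|jk|^{-1/2}$ from \eqref{eq:split}: the first term is only seen by $L\ge JK$, and the others gain $L_0^{-1/2}$ in $L^\infty L^p$ by \eqref{eq:wave}. We apply Lemma \ref{lem:duhamel} with $\delta=0$ at each output frequency $n$.

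The terms with $\min(|j|,|k|)<2^{10}$ are summed by Cauchy--Schwarz. For the others we shift $f^2$ by $l$ and dualize, and we have to show
\begin{equation}\label{eq:hilbert}
\sum_n\sum_{j,k\ne0}\frac{f^0_n\,f^2_{n+j+k}\,f^1_{n+j}\,f^3_{n+k}}{|jk|^{1/2}}\lesssim\prod_{\iota=0}^3\|f^\iota\|_{\ell^2}.
\end{equation}
Use the variables $m=2n+j+k$, $\alpha=j+k$ and $\beta=j-k$. For fixed $m$, the product $f^0_nf^2_{n+j+k}$ depends only on $\alpha$, the product $f^1_{n+j}f^3_{n+k}$ depends only on $\beta$, and $4jk=\alpha^2-\beta^2$. Splitting into $|\beta|\le|\alpha|/2$, $|\beta|\ge2|\alpha|$ and the rest, we find
\[
\sum_{\beta:\,|\beta|\ne|\alpha|}|\alpha^2-\beta^2|^{-1/2}\br\beta^{-1/2}\lesssim\br\alpha^{-1/2}.
\]
By Schur's test, the left side of \eqref{eq:hilbert} is therefore at most a constant times
\[
\sum_m\Big(\sum_{a+b=m}(f^0_af^2_b)^2\Big)^{1/2}\Big(\sum_{a+b=m}(f^1_af^3_b)^2\Big)^{1/2}\le\prod_{\iota=0}^3\|f^\iota\|_{\ell^2}.\qedhere
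\]
\end{proof}

\section{Global Wellposedness}\label{sec:gwp}

\subsection{Almost conservation on long windows}

Fix $1\le q<\infty$ and let $\kappa\in\{1,2\}$. We consider the Riccati equation of the Zakharov--Shabat system,
\begin{equation}\label{eq:riccati}
m_x+\kappa m=u-\mu\bar um^2.
\end{equation}
With $\ell=\ell_\kappa=(\kappa+\partial)^{-1}u$ it reads $m=\ell-\mu(\kappa+\partial)^{-1}(\bar um^2)$. By \eqref{eq:mult}, $(\kappa+\partial)^{-1}$ maps $M_{\infty,q}$ to $M_{\infty,1}$. Hence \eqref{eq:module} gives
\begin{equation}\label{eq:contraction}
\|(\kappa+\partial)^{-1}(\bar ufg)\|_{M_{\infty,1}}\lesssim\|u\|_{M_{\infty,q}}\|f\|_{M_{\infty,1}}\|g\|_{M_{\infty,1}}.
\end{equation}
If $\|u\|_{M_{\infty,q}}$ is small, the contraction principle gives a unique solution $m=m_\kappa$ in the unit ball of $M_{\infty,1}$. It depends smoothly on $u$ and satisfies
\begin{equation}\label{eq:mbound}
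\|m\|_{M_{\infty,1}}\le2\|\ell\|_{M_{\infty,1}}\lesssim\sum_a\br a^{-1}\|\square_au\|_{L^\infty}\lesssim\|u\|_{M_{\infty,q}}.
\end{equation}
In particular we may assume $|m|\le1/2$. For $\mu=1$ the density in the next lemma appears in \cite{klaus26}.

\begin{lemma}\label{lem:conservation}
Let $u$ be a smooth solution which is small in $M_{\infty,q}$ on a time interval. On this interval
\[
E_\kappa=\frac{|m|^2}{1-\mu|m|^2}\qquad\text{and}\qquad J_\kappa=\frac{2\imag(\bar mu)}{1-\mu|m|^2}
\]
satisfy $\partial_tE_\kappa+\partial_xJ_\kappa=0$.
\end{lemma}
\begin{proof}
The function $m$ is $C^1$ in $t$ with values in $M_{\infty,1}$, and so is $m_x$ by \eqref{eq:riccati}. Put
\[
A=\tfrac i2\kappa^2-i\mu|u|^2,\qquad B=i(u_x-\kappa u),\qquad C=-i\mu(\bar u_x+\kappa\bar u).
\]
Then $A_x=uC-\mu\bar uB$, and \eqref{eq:NLS} gives
\[
u_t=B_x+\kappa B+2Au,\qquad\mu\bar u_t=C_x-\kappa C-2\mu A\bar u.
\]
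By these identities and \eqref{eq:riccati}, $P=B+2Am-Cm^2$ satisfies
\[
P_x+(\kappa+2\mu\bar um)P=u_t-\mu\bar u_tm^2.
\]
Differentiating \eqref{eq:riccati} in $t$ shows that $m_t$ solves the same equation. Both functions lie in $M_{\infty,1}$, so $m_t=P$ by \eqref{eq:contraction}. With $z=\bar mu$ and $d=1-\mu|m|^2$ we now have
\begin{align*}
(|m|^2)_t&=-2d\imag(\bar mu_x)+2\kappa(1+\mu|m|^2)\imag z,\\
(|m|^2)_x&=-2\kappa|m|^2+2d\real z,\\
(\imag z)_x&=\imag(\bar mu_x)-\kappa\imag z-2\mu\real z\imag z.
\end{align*}
Therefore $d^2\partial_xJ_\kappa=2d(\imag z)_x+2\mu(|m|^2)_x\imag z=-(|m|^2)_t=-d^2\partial_tE_\kappa$.
\end{proof}

In the next proposition only the amplitude is assumed small. The windowed norm may have any size.

\begin{proposition}\label{prop:window}
Let $2\le p\le\infty$ and $1\le q<\infty$. There is $\varepsilon_0\in(0,1)$ with the following property. Let $u$ be a smooth solution on $I=[t_0,t_1]$ with $u(t_0)\in\D_p$, let $R\ge1$, and assume
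\[
|I|\le\varepsilon_0R,\qquad[u]_{q,I}\le\varepsilon_0.
\]
Then $\|u\|_{p,q;R,I}\lesssim\|u(t_0)\|_{p,q;R}$.
\end{proposition}
\begin{proof}
Let $c_a=\sup_I\|\square_au\|_{p;R}$, $c^\circ_a=\|\square_au(t_0)\|_{p;R}$ and $Z=\|c\|_{\ell^q}$. Then $Z<\infty$ by Lemma \ref{lem:smooth} and \eqref{eq:compare}. Put
\[
b_n=\sum_a\br a^{-1}c_{n+a},\qquad\beta_n=\sum_a\br a^{-1}\sup_I\|\square_{n+a}u\|_{L^\infty}.
\]
We claim that
\begin{equation}\label{eq:claim}
c_n^2\lesssim\sum_a\br a^{-4}(c^\circ_{n+a})^2+\varepsilon_0\sum_a\br a^{-3}c_{n+a}^2+Zb_n\beta_n^2+Z^2\beta_n^4,
\end{equation}
with a constant independent of $\varepsilon_0$. Taking square roots gives
\[
c_n\lesssim\sum_a\br a^{-2}c^\circ_{n+a}+\varepsilon_0^{1/2}\sum_a\br a^{-3/2}c_{n+a}+(Zb_n)^{1/2}\beta_n+Z\beta_n^2.
\]
By Young's inequality, $\|b\|_{\ell^{3q/2}}\lesssim Z$ and $\|\beta\|_{\ell^{2q}}\le\|\beta\|_{\ell^{3q/2}}\lesssim\varepsilon_0$. Taking $\ell^q$ norms, we get $Z\lesssim\|c^\circ\|_{\ell^q}+\varepsilon_0^{1/2}Z$. This proves the proposition if $\varepsilon_0$ is small.

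It remains to prove \eqref{eq:claim}. Passing from $u$ to $G_nu$ shifts the sequences and changes their entries by at most a factor $2$. So we may take $n=0$.

We first compare $E_\kappa$ and $J_\kappa$ with their quadratic parts at a fixed time. Let $\|f\|_*=\sup_a\|\square_af\|_{p;R}$. Expanding a product into blocks gives $\|fg\|_*\lesssim\|f\|_*\|g\|_{M_{\infty,1}}$. By \eqref{eq:mult},
\[
\|f\|_{**}:=\|f\|_*+\|f_x\|_*\sim\sup_a\br a\|\square_af\|_{p;R}.
\]
Define
\[
h=m-\ell=-\mu(\kappa+\partial)^{-1}(\bar um^2),\qquad g=\frac m{1-\mu|m|^2}-\ell=h+\sum_{k\ge1}\mu^km^{k+1}\bar m^k.
\]
We have $\|u\|_*\le Z$, and $\|m\|_{M_{\infty,1}}\lesssim\beta_0\lesssim\varepsilon_0$ by \eqref{eq:mbound}. Hence $\|h\|_{**}\lesssim Z\beta_0^2$ and $\|m\|_{**}\lesssim Z$. The product rule gives $\|m^{k+1}\bar m^k\|_{**}\lesssim k(C\beta_0)^{2k}Z$. Consequently
\begin{equation}\label{eq:gh}
\|\square_ag\|_{p;R}+\|\square_ah\|_{p;R}\lesssim\br a^{-1}Z\beta_0^2,\qquad\|\square_a\ell\|_{p;R}\lesssim\br a^{-1}c_a.
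\end{equation}
Now
\[
E_\kappa-|\ell|^2=\ell\bar h+g\bar\ell+g\bar h,\qquad J_\kappa-2\imag(\bar\ell u)=2\imag(\bar gu).
\]
By \eqref{eq:pairing} and \eqref{eq:gh}, the integrals of these two differences against $\phi_y$ or $(\phi')_y$ have $\ell^{p/2}_y$ norm $O(\mathcal E)$, where $\mathcal E=Zb_0\beta_0^2+Z^2\beta_0^4$.

Next we combine the two values of $\kappa$. Let $v=\ell_1-\ell_2=(1+\partial)^{-1}(2+\partial)^{-1}u$. Then $\ell_1=2v+v_x$, $\ell_2=v+v_x$ and $u=2v+3v_x+v_{xx}$, so that
\[
|\ell_1|^2-|\ell_2|^2=(3+\partial_x)|v|^2,\qquad\imag(\bar\ell_1u)-\imag(\bar\ell_2u)=(3+\partial_x)\imag(\bar vv_x).
\]
Put $\mathcal I_y(t)=\int\phi_y(E_1-E_2)\,dx$. Lemma \ref{lem:conservation} and integration by parts give
\begin{align*}
\mathcal I_y&=\int\big(3\phi_y-R^{-1}(\phi')_y\big)|v|^2\,dx+O_{\ell^{p/2}}(\mathcal E),\\
R\,\frac{d}{dt}\mathcal I_y&=2\int\big(3(\phi')_y-R^{-1}(\phi'')_y\big)\imag(\bar vv_x)\,dx+O_{\ell^{p/2}}(\mathcal E).
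\end{align*}
The weight in the first line lies between $2\phi_y$ and $4\phi_y$. By \eqref{eq:pairing} and \eqref{eq:mult}, the integral in the second line has $\ell^{p/2}$ norm $O(\sum_a\br a^{-3}c_a^2)$. Integrating in time and using \eqref{eq:orth}, we find for $t\in I$
\[
\|v(t)\|_{p;R}^2\lesssim\|v(t_0)\|_{p;R}^2+\varepsilon_0\sum_a\br a^{-3}c_a^2+\mathcal E.
\]
Finally $\|\square_0u(t)\|_{p;R}\lesssim\|v(t)\|_{p;R}$, and $\|v(t_0)\|_{p;R}^2\lesssim\sum_a\br a^{-4}(c_a^\circ)^2$ by \eqref{eq:orth}. This proves \eqref{eq:claim}.
\end{proof}

From now on $\varepsilon_0$ is fixed.

\begin{corollary}\label{cor:small}
There is $\varepsilon_1>0$ such that the hypothesis $[u]_{q,I}\le\varepsilon_0$ in Proposition \ref{prop:window} can be replaced by $\|u(t_0)\|_{p,q;R}\le\varepsilon_1$. In that case
\[
[u]_{q,I}\lesssim\|u\|_{p,q;R,I}\lesssim\|u(t_0)\|_{p,q;R}.
\]
\end{corollary}
\begin{proof}
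The first inequality is \eqref{eq:compare}. The quantity $[u]_{q,[t_0,t]}$ is continuous in $t$ and is $O(\varepsilon_1)$ at $t=t_0$. By Proposition \ref{prop:window} it is $O(\varepsilon_1)$ as long as it is at most $\varepsilon_0$. So it never reaches $\varepsilon_0$.
\end{proof}

\subsection{A priori bounds if $p<\infty$}

\begin{theorem}\label{thm:finite}
Let $2\le p<\infty$, $1\le q<\infty$ and $1/p+1/q>1/2$. Let $u$ be a smooth solution with $u_0\in\D_p$, let $A=1+\|u_0\|_{M_{p,q}}$ and $T\ge1$. Then
\[
\|u(t)\|_{M_{p,q}}\le C(TA)^C
\]
for all $t\in[0,T]$ in the interval of existence, with $C=C(p,q)$.
\end{theorem}
\begin{proof}
For $\lambda\ge1$ put $R=\lambda^2T/\varepsilon_0$. By \eqref{eq:sc1} and \eqref{eq:compare},
\begin{equation}\label{eq:initial}
\|u_\lambda(0)\|_{p,q;R}\lesssim\lambda^{-1/\max(q,2)}(R/\lambda)^{\frac12-\frac1p}A\lesssim\lambda^{-\theta}T^{1/2}A,
\end{equation}
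where $\theta=\frac1p+\frac1{\max(q,2)}-\frac12>0$. This is at most $\varepsilon_1$ for $\lambda=(CT^{1/2}A)^{1/\theta}$. Corollary \ref{cor:small} and \eqref{eq:compare} then give $\|u_\lambda\|_{M_{p,q}}\lesssim1$ up to time $\varepsilon_0R=\lambda^2T$. We return to $u$ with \eqref{eq:sc3}.
\end{proof}

\subsection{A priori bounds if $p=\infty$}

For $p=\infty$ and $q\le2$, the bound \eqref{eq:initial} holds with $\theta=0$. Scaling no longer makes the windowed norm small. What we use instead is that the bound does not depend on $\lambda$.

\begin{theorem}\label{thm:infinite}
Let $1\le q\le2$. There is a constant $C_1\geq1$ with the following property. Let $u$ be a smooth solution, $A=1+\|u_0\|_{M_{\infty,q}}$, $T\ge1$ and $K=\lceil C_1TA^2\rceil$. Then
\[
\|u(t)\|_{M_{\infty,q}}\lesssim K^{2K+2}
\]
for all $t\in[0,T]$ in the interval of existence. In particular, every smooth solution is global.
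\end{theorem}
\begin{proof}
Suppose that $u$ exists on $[0,T']$ with $T'\le T$. Put $t_k=\min(kT/K,T')$ and $\lambda_k=K^{k+1}$. We show by induction that
\begin{equation}\label{eq:induction}
[u_{\lambda_k}]_{q,[0,\lambda_k^2t_k]}\le\varepsilon_0,\qquad0\le k\le K.
\end{equation}
No implicit constant will depend on $k$ or $C_1$. For $k=0$, \eqref{eq:sc2} bounds the left side by $CK^{-1/2}A\le CC_1^{-1/2}$, which suffices if $C_1$ is large.

Assume \eqref{eq:induction} for some $k<K$. Write $\lambda=\lambda_k$ and $R=\lambda^2T/\varepsilon_0$. We apply Proposition \ref{prop:window} to $u_\lambda$ on the whole interval $[0,\lambda^2t_k]$. Together with \eqref{eq:initial} it gives
\[
\|u_\lambda(\lambda^2t_k)\|_{\infty,q;R}\lesssim\|u_\lambda(0)\|_{\infty,q;R}\lesssim T^{1/2}A.
\]
Now rescale by the further factor $K$. By \eqref{eq:sc1},
\[
\|u_{K\lambda}(K^2\lambda^2t_k)\|_{\infty,q;KR}\lesssim K^{-1/2}T^{1/2}A\le C_1^{-1/2}.
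\]
For large $C_1$, Corollary \ref{cor:small} applies from this time on, with windows of length $KR$. It covers a time span $\varepsilon_0KR=K^2\lambda^2\cdot T/K$. Therefore
\[
[u_{K\lambda}]_{q,\,K^2\lambda^2[t_k,t_{k+1}]}\lesssim C_1^{-1/2}.
\]
On the earlier interval, \eqref{eq:sc2} and the induction hypothesis give
\[
[u_{K\lambda}]_{q,\,K^2\lambda^2[0,t_k]}\lesssim K^{-1/q}\varepsilon_0\le C_1^{-1/2}.
\]
Adding the two bounds proves \eqref{eq:induction} for $k+1$, if $C_1$ is large.

Since $t_K=T'$, the estimate follows from \eqref{eq:sc3}. The case $q=1$ and Lemma \ref{lem:smooth} give global existence.
\end{proof}

\subsection{The full range}

Write $\Phi_t(u_0)=u(t)$ for the flow on smooth data, which is now defined for all $t$.

\begin{theorem}\label{thm:main}
Let $\mu=\pm1$, $1\le p\le\infty$ and $1\le q<\infty$, and assume \eqref{eq:range}. For every $T>0$, the map $u_0\mapsto(\Phi_t(u_0))_{|t|\le T}$ has a unique continuous extension from $\D_p$ to a map
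\[
M^s_{p,q}\to C([-T,T],M^s_{p,q}).
\]
This extension is Lipschitz on bounded sets.
\end{theorem}
\begin{proof}
By density it suffices to prove the Lipschitz bound on $[0,T]$ for smooth solutions $u,\tilde u$ with data in $\D_p$ of $M^s_{p,q}$ norm at most $A$. Below, ``bounded'' and ``short'' refer to constants that depend only on $A$, $T$ and the exponents.

Assume first that $(s,p,q)\ne(0,\infty,2)$, so that $s+1/p+1/q>1/2$. If $1/p+1/q>1/2$, let $r=q$. Otherwise choose $r\ge1$ with $1/2-1/p<1/r<s+1/q$. In both cases $r\le q$, $M^s_{p,q}\subset M_{p,r}$, and likewise $X^s_{p,q}\subset X_{p,r}$. Choose $\rho\ge p$ with $\rho>2$ and $1/\rho+1/r>1/2$. If $\rho=\infty$, then $r<2$. So Theorem \ref{thm:finite} or Theorem \ref{thm:infinite} shows that $u$ is bounded in $M_{\rho,r}$ on $[0,T]$.

We upgrade this bound on short intervals $[t_0,t_0+\tau]\subset[0,T]$, using \eqref{eq:linear} each time. All the norms involved are finite, since $u$ is smooth.
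\begin{enumerate}
\item Estimate \eqref{eq:tri1} with $p=\rho$ and a continuity argument in $\tau$ show that $\|u\|_{X_{\rho,r}}$ is bounded on each short interval.
\item After decreasing $\tau$, \eqref{eq:tri1} gives $\|u\|_{X_{p,r}}\le C\|u(t_0)\|_{M_{p,r}}+\frac12\|u\|_{X_{p,r}}$. Iterating over $[0,T]$, we see that $\|u\|_{X_{p,r}}$ is bounded on each short interval.
\item The same argument with \eqref{eq:tri2} bounds $\|u\|_{X^s_{p,q}}$ on each short interval.
\end{enumerate}
The same holds for $\tilde u$. By trilinearity and \eqref{eq:tri2}, on short intervals
\[
\|u-\tilde u\|_{X^s_{p,q}}\le C\|u(t_0)-\tilde u(t_0)\|_{M^s_{p,q}}+\tfrac12\|u-\tilde u\|_{X^s_{p,q}}.
\]
A last iteration gives the Lipschitz bound.

Now let $(s,p,q)=(0,\infty,2)$ and $\rho=\infty$. Fix a small $\varepsilon>0$. By Theorem \ref{thm:infinite} and \eqref{eq:sc2}, there is $\lambda=\lambda(A,T)$ such that $u_\lambda$ and $\tilde u_\lambda$ have $M_{\infty,2}$ norm at most $\varepsilon$ on $[0,\lambda^2T]$. Proposition \ref{prop:endpoint} and a continuity argument show that their $X_{\infty,2}$ norms are $O(\varepsilon)$ on each subinterval $[t_0,t_0+\tau]$ with $\tau\le1$. Hence
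\begin{equation}\label{eq:diff}
\|u_\lambda-\tilde u_\lambda\|_{X_{\infty,2}}\lesssim\|u_\lambda(t_0)-\tilde u_\lambda(t_0)\|_{M_{\infty,2}}+\varepsilon^2\|u_\lambda-\tilde u_\lambda\|_{X_{\infty,2}}.
\end{equation}
We absorb the last term, iterate, and undo the scaling with \eqref{eq:sc2} and \eqref{eq:sc3}.
\end{proof}

\begin{remark}
The proof shows that the smooth approximations converge in $X^s_{p,q}$ on short intervals, after rescaling in the endpoint case. So the limit $u$ satisfies Duhamel's formula with the extended operator $N$. In particular it solves \eqref{eq:NLS} in distributions, with $|u|^2u$ defined as the limit of $|\sigma(D/n)u|^2\sigma(D/n)u$. If $M^s_{p,q}\subset M_{\infty,1}$, then $u$ is the only mild solution in $C(\R,M_{\infty,1})$, by \eqref{eq:module}. For rougher data we do not claim unconditional uniqueness. Nor do we claim that the growth rates in Theorems \ref{thm:finite} and \ref{thm:infinite} are optimal.
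\end{remark}

\begin{corollary}\label{cor:tooth}
If $u_0,\tilde u_0\in M_{\infty,2}$ and $u_0-\tilde u_0\in L^2(\R)$, then the solutions satisfy $u-\tilde u\in C(\R,L^2(\R))$. In particular the flow preserves $L^2(\R)+L^2(\T)$.
\end{corollary}
\begin{proof}
Regularize both data with $\sigma(D/n)$. The difference of the two smooth solutions solves a real-linear equation with coefficients in $C(\R,M^s_{\infty,1})$ and data in $\D_2$. So it lies in $C^1(\R,M^s_{2,1})$ for all $s$. By Proposition \ref{prop:endpoint} with $p=2$, estimate \eqref{eq:diff} also holds with $X_{2,2}$ and $M_{2,2}=L^2$ in place of $X_{\infty,2}$ and $M_{\infty,2}$. Thus the rescaled differences are bounded in $X_{2,2}$ on each subinterval, uniformly in $n$. By Fatou's lemma their limit has finite $X_{2,2}$ norm, and hence is continuous with values in $L^2$.

For the last claim, note that the flow commutes with translations, and that the periodic elements of $M_{\infty,2}$ are exactly the periodic $L^2_{\rm loc}$ functions.
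\end{proof}

\section{Illposedness outside the Range}\label{sec:ill}

If $s\ge0$ and \eqref{eq:range} fails, then $q>2$ and $s+1/p+1/q\le1/2$. In this case a small perturbation, spread over many high frequencies, can change the phase of the low frequencies by a fixed amount. The same mechanism is known on the torus below $L^2$, see \cite{guooh}. As in Bejenaru--Tao \cite{bejenarutao}, we pass from the cubic Picard iterate to the solution by using wellposedness in a second space, which here is $M_{\infty,2}$.

\begin{theorem}\label{thm:ill}
Let $2<q<\infty$, $s+1/p+1/q\le1/2$ and $t\ne0$. There are Schwartz functions $u_0$ and $u_{0,n}$ such that $u_{0,n}\to u_0$ in $M^s_{p,q}$, but $\Phi_t(u_{0,n})$ does not converge to $\Phi_t(u_0)$ in $\Sc'(\R)$.
\end{theorem}
\begin{proof}
Dilations and conjugation are isomorphisms of $M^s_{p,q}$, so we may take $t=1$. Fix $f\in\Sc$ with spectrum in $[-1,1]$ and $f(0)\ne0$. For large $n$ let
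\begin{gather*}
\Gamma_n=(5+10\Z)\cap[n,n^2],\qquad\Sigma_n=\sum_{j\in\Gamma_n}\frac1j\sim\log n,\\
g_n(x)=\sum_{j\in\Gamma_n}(j\Sigma_n)^{-1/2}e^{ijx}f(x/j).
\end{gather*}
The $j$th summand has spectrum in $[j-1,j+1]$. Hence $\|g_n\|_{M_{\infty,2}}\lesssim1$, and
\[
\|g_n\|_{M^s_{p,q}}\lesssim\Sigma_n^{-1/2}\big\|j^{s+1/p-1/2}\big\|_{\ell^q(\Gamma_n)}\le\Sigma_n^{1/q-1/2}\to0.
\]
We take $u_0=\varepsilon f$ and $u_{0,n}=\varepsilon(f+g_n)$, with $\varepsilon$ small and independent of $n$.

Write $N(w)=N(w,w,w)$. Let $u$ be a smooth solution with $\|u(0)\|_{M_{\infty,2}}\lesssim\varepsilon$. By \eqref{eq:linear}, Proposition \ref{prop:endpoint} and a continuity argument, $\|u\|_{X_{\infty,2}}\lesssim\varepsilon$ on $[0,1]$. Inserting Duhamel's formula into itself then gives
\begin{equation}\label{eq:expansion}
\|u-S(\cdot)u(0)-N(S(\cdot)u(0))\|_{X_{\infty,2}}\lesssim\varepsilon^5.
\end{equation}

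Put $U=S(t)f$ and $W=S(t)g_n$. We test against the Schwartz function $U(1)$, which is orthogonal to $W(1)$. By \eqref{eq:expansion},
\begin{multline*}
\int\big(\Phi_1(u_{0,n})-\Phi_1(u_0)\big)\overline{U(1)}\,dx\\
=-2i\mu\varepsilon^3\int_0^1\!\!\int\big(|U+W|^2(U+W)-|U|^2U\big)\bar U\,dx\,dt+O(\varepsilon^5),
\end{multline*}
uniformly in $n$. The terms with an odd number of factors $W$ or $\bar W$ have spectrum in $5+10\Z+[-4,4]$, so they integrate to zero. The term $W^2\bar U^2$ and the off-diagonal part of $2|W|^2|U|^2$ also have spectrum away from $0$. The double integral therefore equals
\[
2\sum_{j\in\Gamma_n}\frac1{j\Sigma_n}\int_0^1\!\!\int\big|(S(t/j^2)f)(x/j-2t)\big|^2|U(t,x)|^2\,dx\,dt.
\]
By dominated convergence this tends to $2\|f\|_{L^2}^2\int_0^1|f(-2t)|^2\,dt>0$ as $n\to\infty$. For small $\varepsilon$ the tested difference thus stays away from zero.
\end{proof}

For $s<0$ the flow can still be continuous, as it is in $H^s$ for $s>-1/2$ \cite{hgkv}. By \cite[Section 6]{klaus} it is not $C^3$. For completeness we exclude Lipschitz dependence, using Galilean invariance and the small dispersion limit of Christ--Colliander--Tao \cite{cct}.

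\begin{theorem}\label{thm:illneg}
Let $s<0$. Then $\Phi_1$ is not Lipschitz for the $M^s_{p,q}$ norm on any set $\{u_0\in\D_p:\|u_0\|_{M^s_{p,q}}<\eta\}$, $\eta>0$.
\end{theorem}
\begin{proof}
Suppose that it is. If $w(t)\in\D_p$, then Peetre's inequality and dominated convergence give $\br n^{-s}\|G_nw(t)\|_{M^s_{p,q}}\to\|w(t)\|_{M_{p,q}}$ as $n\to\infty$. So for any two smooth solutions the assumed bound applies to $G_nu$ and $G_n\tilde u$ when $n$ is large. In the limit,
\begin{equation}\label{eq:globallip}
\|\Phi_1(u_0)-\Phi_1(\tilde u_0)\|_{M_{p,q}}\le C\|u_0-\tilde u_0\|_{M_{p,q}}\qquad\text{for all }u_0,\tilde u_0\in\D_p.
\end{equation}

Take $f$ as in the previous proof, $a>0$, and $u_0=af(\varepsilon x)$. Then $U^\varepsilon(t,y)=u(t,y/\varepsilon)$ solves $iU_t+\varepsilon^2U_{yy}=2\mu|U|^2U$ with data $af$. The Schwartz function $afe^{-2i\mu ta^2|f|^2}$ solves the same problem up to an error $O_a(\varepsilon^2)$ in the algebra $M_{p,1}$. By Gronwall's inequality and a continuity argument,
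\[
U^\varepsilon(1)\to F_a:=afe^{-2i\mu a^2|f|^2}\quad\text{in }M_{p,1}\subset L^p\quad\text{as }\varepsilon\to0.
\]
We have $\|F(\varepsilon\,\cdot)\|_{M_{p,q}}\ge\varepsilon^{-1/p}\|\sigma(\varepsilon D)F\|_{L^p}$ for every $F$, and $\|f(\varepsilon\,\cdot)\|_{M_{p,q}}\lesssim\varepsilon^{-1/p}$. So \eqref{eq:globallip} yields $\|F_a-F_b\|_{L^p}\lesssim|a-b|$ for all $a,b>0$. This is false, since $|\partial_aF_a|\ge4a^2|f|^3$.
\end{proof}

\end{document}
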